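\documentclass[a4paper,twoside]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\epsilon\varepsilon
\newcommand\bbR{\mathbb{R}}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\bbQ{\mathbb{Q}}
\newcommand\bbT{\mathbb{T}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ptp{\mathbin{\widehat{\otimes}}}
\newcommand\apschur{\mathrm{AP}_{p,\mathrm{cb}}^{\mathrm{Schur}}}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\diag{diag}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

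\title{Higher rank lattices without Grothendieck's approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haagerup and de Laat showed that simple Lie groups of higher rank fail the Approximation Property for groups. Equivalently, the reduced $C^*$-algebras of their lattices fail the operator space version of Grothendieck's approximation property. We show that the obstruction is already present at the level of Banach spaces. Every connected simple Lie group of real rank at least two contains a lattice whose reduced $C^*$-algebra, full $C^*$-algebra and Fourier algebra fail Grothendieck's approximation property itself. The groups $\SL(3,\bbZ)$ and $\Sp(2,\bbZ)$ are examples. The noncommutative $L^p$-spaces of these lattices fail the property for $p>4$, and those of $\SL(n,\bbZ)$ fail it for $p>2+\frac{2}{n-2}$. For $\Sp(2,\bbZ)$ and for $n\geq4$, these ranges are larger than the ones previously known for the operator space property.
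\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}
Let $\Gamma$ be a countable group, and let $\lambda$ be its left-regular representation. The operators $\lambda_g$ generate the reduced $C^*$-algebra $C^*_\lambda(\Gamma)$ and the von Neumann algebra $L(\Gamma)$. The canonical trace $\tau$ on $L(\Gamma)$ gives the noncommutative $L^p$-spaces $L^p(L(\Gamma))$, and $L^1(L(\Gamma))$ is isometric to the Fourier algebra $A(\Gamma)$. This paper is about finite-rank approximation on these Banach spaces.

\begin{dfn}
A Banach space $E$ has \emph{Grothendieck's approximation property} (GAP) if for every compact set $C\subset E$ and every $\epsilon>0$ there is a bounded finite-rank operator $T$ on $E$ with $\|Tx-x\|\leq\epsilon$ for all $x\in C$.
\end{dfn}

The first space without the GAP was constructed by Enflo \cite{enflo}, and Szankowski proved that $\mathcal{B}(\ell^2)$ is another one \cite{szankowski}. For operator spaces there is a stronger property, the operator approximation property (OAP), in which matrix coefficients are allowed. We reserve the abbreviation AP for the Approximation Property for groups of Haagerup and Kraus \cite{haagerupkraus}. They proved that a discrete group $\Gamma$ has the AP if and only if $C^*_\lambda(\Gamma)$ has the OAP, and that a group and its lattices have the AP simultaneously. So for a lattice $\Gamma$ in a Lie group $G$,
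\begin{equation} \label{eq:implications}
 G \textrm{ has the AP} \iff C^*_\lambda(\Gamma) \textrm{ has the OAP} \implies C^*_\lambda(\Gamma) \textrm{ has the GAP}.
\end{equation}

Lafforgue and de la Salle proved that $\SL(3,\bbR)$ fails the AP \cite{ldls}. Haagerup and de Laat proved this for $\Sp(2,\bbR)$, and hence for all connected simple Lie groups with finite center and real rank at least two \cite{hdl}. They later removed the assumption on the center \cite{hdl2}, and with Knudby they determined all connected Lie groups with the AP \cite{hkdl}.

These results have $L^p$-versions, which we describe for $p>2$. The space $L^p(L(\Gamma))$ fails the OAP for lattices in $\SL(3,\bbR)$ if $p>4$ \cite{ldls}. For lattices in an arbitrary simple Lie group of higher rank it fails the OAP if $p>12$ \cite{delaat}, \cite{hdl2}, and in fact if $p>10$ (see the introduction of \cite{dldls}). Over non-archimedean fields, Liao reached $p>4$ for the symplectic group \cite{liao}. For lattices in $\SL(2d-1,\bbR)$, de Laat and de la Salle obtained the range $p>2+\frac{2}{d-1}$ \cite{dldls}. Recently, Lai and Liu showed that for $\SL(3,\bbR)$ the obstruction behind these results, which comes from Schur multipliers, disappears for $2<p\leq4$ \cite{lailiu}.

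All of this work relies on complete boundedness, and it gives no information on the GAP. Whether $C^*_\lambda(\SL(3,\bbZ))$ has the GAP is recorded as an open problem in \cite{dlskakeya}, where this algebra is put forward as a candidate for the first natural separable space without it. Noncommutative $L^p$-spaces without the GAP are known to exist, by \cite[Theorem 2.19]{jnrx} for $p>80$ and by recent work of Huang and Xu \cite{huangxu} for every $p\in(1,\infty)\setminus\{2\}$. These existence proofs are indirect and go through ultrapowers of Schatten classes.

Our first result solves the problem for $\SL(3,\bbZ)$. As in \cite{hdl}, the group $\Sp(2,\bbZ)$ consists of $4\times4$ matrices.

\begin{thmA}
Let $\Gamma$ be a subgroup of finite index in $\SL(n,\bbZ)$, where $n\geq3$, or in $\Sp(2,\bbZ)$. Put $m=n-2$ in the first case and $m=1$ in the second. Then $C^*_\lambda(\Gamma)$, $C^*(\Gamma)$ and $A(\Gamma)$ do not have the GAP. Neither does $L^p(L(\Gamma))$, for any $p\in[1,\infty)$ with
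\begin{equation} \label{eq:range}
 \Bigl|\frac1p-\frac12\Bigr|>\frac{1}{2m+2}.
\end{equation}
\end{thmA}

For $p>2$, condition \eqref{eq:range} reads $p>2+\frac2m$. Since linear groups are exact \cite{ghw}, Theorem A gives exact $C^*$-algebras without the GAP. It extends to all simple Lie groups of higher rank as follows.

\begin{thmB}
Let $G$ be a connected simple Lie group of real rank $r\geq2$, with arbitrary center. Then $G$ contains a lattice $\Gamma$ for which the conclusions of Theorem A hold with $m=\max\{1,r-2\}$.
\end{thmB}

In fact, every arithmetic lattice of $\bbQ$-rank $r$ has this property. By \eqref{eq:implications}, Theorem B contains the main theorems of \cite{hdl} and \cite{hdl2}. The same estimates enlarge the known ranges for the OAP, and here they apply to all lattices, cocompact or not.

\begin{thmC}
Let $\Gamma$ be any lattice in a connected simple Lie group $G$ of real rank $r\geq2$. Put $m=\max\{1,r-2\}$, or $m=n-2$ if $G=\SL(n,\bbR)$. If $p\in(1,\infty)$ satisfies \eqref{eq:range}, then $L^p(L(\Gamma))$ does not have the OAP.
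\end{thmC}

Thus the general bound $p>10$ becomes $p>4$, and the bound $p>2+\frac{2}{d-1}$ for $\SL(2d-1,\bbR)$ becomes $p>2+\frac{2}{2d-3}$. De la Salle asked whether $L^p(L(\SL(2d-1,\bbZ)))$ has the OAP whenever $|\frac1p-\frac12|\leq\frac1{2d}$; this is the second part of \cite[Question 1.1]{dlskakeya}. The answer is therefore negative for every $d\geq3$.

The proof follows Enflo's scheme of comparing averaged traces. We construct probability measures $\mu_k$ on $\Gamma$ that escape to infinity and for which the tensors $\sum_g\mu_k(g)\lambda_g\otimes\lambda_g^*$ converge in the projective norm of Banach spaces. Several ingredients come from earlier work. Moving to infinity by steps inside small subgroups is Lafforgue's strategy \cite{lafforgue}, which also underlies \cite{ldls} and \cite{hdl}. Our measures are products of averages over root subgroups. Such products, together with estimates in Heisenberg groups, were introduced by Oppenheim in his proof of Banach property (T) \cite{oppenheim}, and were adapted to the symplectic group in \cite{dldls2}. Using shears to separate regions of a dual torus is familiar from proofs of relative property (T) \cite{burger}, \cite{shalom}. The step that removes complete boundedness is Lemma \ref{lem:core}. It pairs a block of rank one with a flat block and averages over phases, an idea that goes back to Szankowski \cite{szankowski} in the setting of matrices.

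Section \ref{sec:preliminaries} collects what we need about tensors and root subgroups. Section \ref{sec:main} contains the main estimate and the proof of Theorem A. Theorem B is proved in Section \ref{sec:lie}, and Theorem C in Section \ref{sec:schur}.

\section{Root subgroups and Grothendieck's approximation property} \label{sec:preliminaries}

\subsection{Projective tensor products}
We write $E\ptp F$ for the projective tensor product of Banach spaces. The following is the easy half of Grothendieck's criterion (see \cite[Theorem 1.e.4]{lt}).

\begin{lem} \label{lem:grothendieck}
Let $E$ and $F$ be Banach spaces with a bounded bilinear pairing $\langle\cdot,\cdot\rangle$. Suppose that $\sum_ix_i\otimes y_i\in E\ptp F$ satisfies $\sum_i\langle x_i,y_i\rangle=1$, and that $\sum_i\langle x,y_i\rangle x_i=0$ for all $x\in E$. Then $E$ does not have the GAP.
\end{lem}
\begin{proof}
After rescaling, $x_i\to0$ and $\sum_i\|y_i\|<\infty$. The functional $T\mapsto\sum_i\langle Tx_i,y_i\rangle$ is then continuous for uniform convergence on the compact set $\{0,x_1,x_2,\ldots\}$. It vanishes on operators of rank one and equals $1$ at the identity.
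\end{proof}

Let $2<p\leq\infty$, and let $p'$ be the conjugate exponent. Put $E_p(\Gamma)=L^p(L(\Gamma))$ for $p<\infty$, and $E_\infty(\Gamma)=C^*_\lambda(\Gamma)$. We pair this space with $L^{p'}(L(\Gamma))$ by $\langle x,y\rangle=\tau(xy)$. For $a\in\ell^1(\Gamma)$, let
\[
 \Delta(a)=\sum_{g\in\Gamma}a(g)\,\lambda_g\otimes\lambda_g^*\in E_p(\Gamma)\ptp L^{p'}(L(\Gamma)),
\]
and denote the norm of this tensor by $\|a\|_{\Gamma,p}$. We write $\delta_g$ for the point mass at $g$.

\begin{dfn} \label{dfn:admissible}
A seminorm $N$ on $\ell^1(\Gamma)$ is \emph{$p$-admissible} if
\begin{enumerate}
 \item $N(a)\leq\|a\|_1$ for all $a$;
 \item $N(\delta_g*a*\delta_h)=N(a)$ for all $a$ and all $g,h\in\Gamma$;
 \item $N(a)\leq\|a\|_{\Lambda,p}$ whenever $a$ is supported in an amenable subgroup $\Lambda$.
\end{enumerate}
\end{dfn}

The first two conditions imply that
\begin{equation} \label{eq:bimodule}
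 N(b*a*b')\leq\|b\|_1\,N(a)\,\|b'\|_1,\qquad a,b,b'\in\ell^1(\Gamma).
\end{equation}

\begin{exm} \label{exm:admissible}
The norm $\|\cdot\|_{\Gamma,p}$ is $p$-admissible. Indeed, multiplication by unitaries is isometric on both tensor factors, and the spaces of a subgroup embed isometrically in those of $\Gamma$.

By a \emph{group $C^*$-algebra} of $\Gamma$ we mean a completion $A$ of $\bbC[\Gamma]$ in a $C^*$-norm that dominates the reduced norm. It pairs with $L^1(L(\Gamma))$ through the map $A\to C^*_\lambda(\Gamma)$. The norm of $\sum_ga(g)\,g\otimes\lambda_g^*$ in $A\ptp L^1(L(\Gamma))$ is $\infty$-admissible, because for amenable $\Lambda$ the natural map $C^*_\lambda(\Lambda)=C^*(\Lambda)\to A$ is contractive.
\end{exm}

\subsection{Root subgroups} \label{subsec:roots}
Let $\Phi$ be the root system $A_{n-1}$, with $n\geq3$, or $C_2$. Put $m(A_{n-1})=n-2$ and $m(C_2)=1$. Let $x_\gamma(t)$, $\gamma\in\Phi$, be the standard root elements of $\SL(n,\bbR)$ or $\Sp(2,\bbR)$, respectively.

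For a positive system $\Pi\subset\Phi$ and an integer $q\geq1$, let $U_\Pi(q)$ be the nilpotent group generated by the $x_\gamma(q)$ with $\gamma\in\Pi$. Order $\Pi$ by increasing height. We use two consequences of Chevalley's commutator formula \cite[Chapter 3]{steinberg}.
\begin{enumerate}
 \item[(U1)] Every element of $U_\Pi(q)$ is uniquely of the form $\prod_{\gamma\in\Pi}x_\gamma(qt_\gamma)$, with coordinates $t_\gamma\in\bbZ$.
 \item[(U2)] The $\gamma$-coordinate of the product of the elements with coordinates $t$ and $t'$ is $t_\gamma+t'_\gamma$ plus a polynomial in $t,t'$. Each monomial of this polynomial is a product of at least two coordinates whose roots add up to $\gamma$.
\end{enumerate}

\begin{dfn}
A \emph{$\Phi$-family} in a group $\Gamma$ is a family $(u_\gamma)_{\gamma\in\Phi}$ of elements of $\Gamma$ with the following property. There is a $q\geq1$ such that, for every positive system $\Pi$, the assignment $x_\gamma(q)\mapsto u_\gamma$ extends to an injective homomorphism $U_\Pi(q)\to\Gamma$.
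\end{dfn}

A subgroup of finite index in $\SL(n,\bbZ)$ or $\Sp(2,\bbZ)$ contains the $\Phi$-family $u_\gamma=x_\gamma(q)$ for a suitable $q$. In any $\Phi$-family, each $u_\gamma$ is a basis element of one of the free abelian groups $V_j$ or $V_\beta$ described next.

\begin{exm}[The special linear groups] \label{exm:sl}
Let $\Phi=A_{n-1}$, and write $u_{ij}$ for the element attached to the root $e_i-e_j$. Let $V_j\cong\bbZ^{n-1}$ be the group with basis $\{u_{ij}\mid i\neq j\}$. Fix $i\neq j$. The elements $u_{il}$ with $l\neq i,j$ form a basis of a free abelian group $H$, and
\[
 u_{il}u_{lj}u_{il}^{-1}=u_{lj}u_{ij}^{q},\qquad u_{il}u_{kj}=u_{kj}u_{il}\quad(k\neq l,j).
\]
All roots involved are positive for an ordering of the indices in which $i$ comes first and $j$ comes last. Hence $V_j$ and $H$ generate a copy of $V_j\rtimes H$.
\end{exm}

\begin{exm}[The symplectic group] \label{exm:sp}
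Let $\Phi=C_2$. Let $\beta$ be a short root, and let $\pm\alpha$ be the short roots orthogonal to it. Put
\[
 y=u_{\beta-\alpha},\quad z=u_\beta,\quad w=u_{\beta+\alpha},\quad x=u_\alpha,\quad x'=u_{-\alpha}.
\]
Let $V_\beta\cong\bbZ^3$ be the group with basis $y,z,w$. For $s\in\bbZ$ we have
\[
 x^syx^{-s}=yz^{\pm qs}w^{\pm q^2s^2},\qquad x^szx^{-s}=zw^{\pm2qs},\qquad xw=wx,
\]
with signs that do not depend on $s$. For $\beta=e_1+e_2$, this is the action $B\mapsto ABA^t$ of $\diag(A,(A^t)^{-1})$ on the matrices $\left(\begin{smallmatrix}I&B\\0&I\end{smallmatrix}\right)$ with $B$ symmetric. The other cases are conjugate to this one under the Weyl group. Since $\{\alpha,\beta-\alpha,\beta,\beta+\alpha\}$ is a positive system, $V_\beta$ and $x$ generate a copy of $V_\beta\rtimes\bbZ$. The same statements hold for $x'$, with $y$ and $w$ interchanged.
\end{exm}

\subsection{Smooth averages}
Let $\bbT=\bbR/\bbZ$ and $e(t)=e^{2\pi it}$. Fix a smooth function $\psi:\bbR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $L>4$ and $j\in\bbZ$, put
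\[
 \kappa_L(j)=\int_\bbR\psi(L\xi)e(-j\xi)\,d\xi=L^{-1}\widehat\psi(j/L).
\]
Then $\sum_j\kappa_L(j)e(j\xi)=\psi(L\xi)$ for $|\xi|\leq\frac12$. Since $\widehat\psi$ is a Schwartz function,
\begin{equation} \label{eq:kappa}
\begin{gathered}
 \sum_j\kappa_L(j)=1,\qquad \sum_j|\kappa_L(j)|\Bigl(1+\frac{|j|}{L}\Bigr)\leq C,\\
 \sum_j|\kappa_L(j+i)-\kappa_L(j)|\leq C\frac{|i|}{L},
\end{gathered}
\end{equation}
with $C$ independent of $L$ and $i$. For a group element $u$ of infinite order, define
\[
 \kappa_L[u]=\sum_j\kappa_L(j)\delta_{u^j},\qquad \partial_L[u]=\kappa_{2L}[u]-\kappa_L[u].
\]
The Fourier transform of $\kappa_L[u]$ on $\bbT$ is supported where $|\xi|\leq\frac2L$. That of $\partial_L[u]$ is supported where $\frac1{2L}\leq|\xi|\leq\frac2L$.

\section{The groups $\SL(n,\bbZ)$ and $\Sp(2,\bbZ)$ have $C^*$-algebras without Grothendieck's approximation property} \label{sec:main}
Throughout this section, $\Gamma$ is a countable group containing a $\Phi$-family, and $m=m(\Phi)$. Theorem A is a special case of the following result.

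\begin{thm} \label{thm:family}
No group $C^*$-algebra of $\Gamma$ has the GAP. If $p\in[1,\infty)$ satisfies \eqref{eq:range}, then $L^p(L(\Gamma))$ does not have the GAP.
\end{thm}

It follows from a single estimate.

\begin{prp} \label{prp:cauchy}
There are finitely supported probability measures $\mu_k$ on $\Gamma$, with $\sup_g\mu_k(g)\to0$, that have the following property. For every $p\in(2+\frac2m,\infty]$ there are constants $C_1,C_2>0$ such that
\[
 N(\mu_{k+1}-\mu_k)\leq C_1e^{-C_2k}
\]
for all $k\geq1$ and every $p$-admissible seminorm $N$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:family} using Proposition \ref{prp:cauchy}]
Let $2+\frac2m<p\leq\infty$, and put $E=E_p(\Gamma)$ and $F=L^{p'}(L(\Gamma))$. By Example \ref{exm:admissible}, the tensors $\Delta(\mu_k)$ converge in $E\ptp F$ to some $\sum_ix_i\otimes y_i$.

The bounded functional $x\otimes y\mapsto\langle x,y\rangle$ equals $1$ on each $\Delta(\mu_k)$, so $\sum_i\langle x_i,y_i\rangle=1$. For $g\in\Gamma$, the bounded map $x\otimes y\mapsto\langle\lambda_g,y\rangle x$ sends $\Delta(\mu_k)$ to $\mu_k(g)\lambda_g$, which tends to $0$. Hence $\sum_i\langle x,y_i\rangle x_i=0$ for $x=\lambda_g$, and by density for all $x\in E$. By Lemma \ref{lem:grothendieck}, $E$ does not have the GAP.

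Interchanging the two tensor factors gives the same conclusion for $F$. This covers the exponents below $2$, including $1$. For $p=\infty$, the argument applies with any group $C^*$-algebra in place of $E$.
\end{proof}

\begin{cor}
Let $\Gamma=\bigcup_n\SL(n,\bbZ)$ and $1\leq p<\infty$. Then $L^p(L(\Gamma))$ has the GAP if and only if $p=2$.
\end{cor}

The rest of the section is devoted to Proposition \ref{prp:cauchy}. We begin with an estimate in a semidirect product $\Lambda=V\rtimes H$, where $V\cong\bbZ^d$ and $H$ is a countable abelian group acting faithfully on $V$. Identify $L(V)$ with $L^\infty(\bbT^d)$, so that $\lambda_v$ is the function $\zeta\mapsto e(v\cdot\zeta)$ and $\tau$ is integration against the Haar probability measure $|\cdot|$. The dual action of $H$ on $\bbT^d$ is given by $v\cdot(s\zeta)=(s^{-1}vs)\cdot\zeta$. It satisfies $\lambda_sf\lambda_s^*=f\circ s^{-1}$ for $f\in L^\infty(\bbT^d)$.

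\begin{lem} \label{lem:core}
Let $S_1,S_2\subset H$ be non-empty finite sets such that the $M=|S_1||S_2|$ products $st$, with $s\in S_1$ and $t\in S_2$, are distinct. Let $\sigma_i$ be the uniform probability measure on $S_i$. Let $\nu\in\ell^1(V)$, and let $F,\Omega\subset\bbT^d$ be Borel sets of positive measure such that $f=\sum_v\nu(v)\lambda_v$ vanishes outside $F$. Assume that, for some $\rho,\epsilon_0>0$:
\begin{enumerate}
 \item[(i)] the sets $sF$, $s\in S_1$, are pairwise disjoint, and so are the sets $t^{-1}F$, $t\in S_2$;
 \item[(ii)] the sets $sF$, $t^{-1}F$, $s^{-1}\Omega$ and $t\Omega$ lie in $[-\rho,\rho]^d$ modulo $\bbZ^d$, for all $s\in S_1$ and $t\in S_2$;
 \item[(iii)] $\sum_v|\nu(v)|\,|e(v\cdot s^{-1}t\eta)-1|\leq\epsilon_0$ for all $s\in S_1$, $t\in S_2$ and $\eta\in\Omega$.
\end{enumerate}
Then, for $2<p\leq\infty$,
\[
 \|\sigma_1*\nu*\sigma_2\|_{\Lambda,p}\leq\epsilon_0+\|\nu\|_1\Bigl(M^{\frac1p-\frac12}+4M^3\rho\Bigr)\Bigl(\frac{|F|}{|\Omega|}\Bigr)^{\frac1p}.
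\]
\end{lem}
\begin{proof}
Below, $s$ runs over $S_1$ and $t$ over $S_2$. For $\xi\in\bbT^d$ and a character $\chi\in\widehat H$, put $f_{s,t}=f(\,\cdot-s^{-1}t\xi)$ and $r=\mathbf{1}_{\xi+\Omega}$, and define
\[
 X=\frac1M\sum_{s,t}\chi(st)\,\lambda_sf_{s,t}\lambda_t,\qquad
 Y=\frac1{|\Omega|}\sum_{s,t}\overline{\chi(st)}\,\lambda_s^*\,r\,\lambda_t^*.
\]
These depend continuously on $(\xi,\chi)$, as elements of $E_p(\Lambda)$ and $L^{p'}(L(\Lambda))$ respectively.

We first compute the Bochner integral of $X\otimes Y$ over $\bbT^d\times\widehat H$. Writing $h=s^{-1}t$, we have the absolutely convergent expansion
\[
 X=\frac1M\sum_{s,t}\sum_{v\in V}\chi(st)\nu(v)e(-v\cdot h\xi)\,\lambda_{svt}.
\]
Since $H$ is abelian, $\lambda_s^*r\lambda_t^*=\lambda_t^*\mathbf{1}_{h\xi+h\Omega}\lambda_s^*$. Moreover, for $\zeta\in\bbT^d$, the substitution $h\xi=\zeta-h\eta$ gives
\[
 \frac1{|\Omega|}\int_{\bbT^d}e(-v\cdot h\xi)\mathbf{1}_{h\xi+h\Omega}(\zeta)\,d\xi=b_h(v)\,e(-v\cdot\zeta),
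\]
where $b_h(v)=\frac1{|\Omega|}\int_\Omega e(v\cdot h\eta)\,d\eta$. By the orthogonality of characters, it follows that
\[
 \iint\chi(st)e(-v\cdot h\xi)\,Y\,d\xi\,d\chi=b_h(v)\,\lambda_{svt}^*.
\]
Integrating the expansion of $X$ term by term, we obtain the identity
\[
 \iint X\otimes Y\,d\xi\,d\chi=\Delta(a),\qquad a=\frac1M\sum_{s,t,v}\nu(v)b_{s^{-1}t}(v)\,\delta_{svt},
\]
in the projective tensor product. By (iii), $\|a-\sigma_1*\nu*\sigma_2\|_1\leq\epsilon_0$. It remains to bound the integral of $\|X\|_p\|Y\|_{p'}$.

Call $\xi$ bad if one of the points $t\xi-\tilde t\xi$ or $s^{-1}\xi-\tilde s^{-1}\xi$ lies in $[-2\rho,2\rho]^d$ modulo $\bbZ^d$, for some $t\neq\tilde t$ in $S_2$ or $s\neq\tilde s$ in $S_1$. There are at most $M^2$ such unordered pairs. As $H$ acts faithfully, each pair defines a non-zero endomorphism of $\bbT^d$, and some coordinate of this endomorphism is uniformly distributed on $\bbT$. The bad set therefore has measure at most $4M^2\rho$. On it we use the triangle inequality:
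\[
 \|X\|_p\leq\|f\|_p\leq\|\nu\|_1|F|^{\frac1p},\qquad \|Y\|_{p'}\leq M|\Omega|^{-\frac1p}.
\]

Now let $\xi$ not be bad. We have
\[
 \lambda_sf_{s,t}\lambda_t=(f_{s,t}\circ s^{-1})\lambda_{st}=\lambda_{st}(f_{s,t}\circ t).
\]
The function $f_{s,t}\circ s^{-1}$ vanishes outside $sF+t\xi$, and $f_{s,t}\circ t$ vanishes outside $t^{-1}F+s^{-1}\xi$. The $M$ sets $sF+t\xi$ are pairwise disjoint: for equal $t$ this is (i), and for different $t$ it follows from (ii) and the choice of $\xi$. In the same way, the $M$ sets $t^{-1}F+s^{-1}\xi$ are pairwise disjoint. Hence $X^*X=M^{-2}\sum_{s,t}|f_{s,t}\circ t|^2$, the summands have disjoint supports, and
\[
 \|X\|_p=M^{\frac1p-1}\|f\|_p\leq M^{\frac1p-1}\|\nu\|_1|F|^{\frac1p}.
\]
Next, write $Y=|\Omega|^{-1}Y_1rY_2$, where
\[
 Y_1=\sum_s\overline{\chi(s)}\lambda_s^*r,\qquad Y_2=\sum_t\overline{\chi(t)}\,r\lambda_t^*.
\]
By (ii) and the choice of $\xi$, the sets $s^{-1}(\xi+\Omega)$ are pairwise disjoint, and so are the sets $t(\xi+\Omega)$. Thus $Y_1^*Y_1=|S_1|r$ and $Y_2Y_2^*=|S_2|r$, which gives
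\[
 \|Y\|_{p'}\leq|\Omega|^{-1}M^{\frac12}\|r\|_{p'}=M^{\frac12}|\Omega|^{-\frac1p}.
\]
Adding the contributions of the two sets of $\xi$ proves the lemma.
\end{proof}

We apply this to two kinds of nilpotent groups. From now on, $p\in(2+\frac2m,\infty]$ is fixed. The notation $\lesssim$ stands for an inequality up to a constant that depends only on $p$, $\Phi$ and the structure constants of the groups involved. The same convention applies to the exponents $c>0$ and to the words ``sufficiently large''.

\begin{lem} \label{lem:heisenberg}
Let $\Lambda=V\rtimes H$, where $V$ has basis $z,y_1,\ldots,y_m$ and $H$ has basis $x_1,\ldots,x_m$. Suppose that $x_ly_lx_l^{-1}=y_lz^{n_l}$ with $n_l\neq0$, and that $x_l$ commutes with $z$ and with $y_k$ for $k\neq l$. Let $R$ be a sufficiently large integer, $L\geq R^{3m+3}$, $B\in\{1,R^2\}$ and $L_1,\ldots,L_m\in\{L,2L\}$. Put
\[
 \nu=\partial_{BL}[z]*\kappa_{L_1}[y_1]*\cdots*\kappa_{L_m}[y_m].
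\]
Given a partition $\{1,\ldots,m\}=I_1\sqcup I_2$, let $\sigma_i$ be the uniform probability measure on
\[
 S_i=\Bigl\{\prod_{l\in I_i}x_l^{16Bj_l}\Bigm|0\leq j_l<R\Bigr\}.
\]
Then $\|\sigma_1*\nu*\sigma_2\|_{\Lambda,p}\lesssim R^{-c}$ for some $c>0$.
\end{lem}
\begin{proof}
Let $\theta,\xi_1,\ldots,\xi_m$ be the coordinates dual to $z,y_1,\ldots,y_m$. The element $\prod_lx_l^{s_l}$ fixes $\theta$ and replaces $\xi_l$ by $\xi_l-n_ls_l\theta$. For $\epsilon>0$ to be chosen later, put
\begin{align*}
 F&=\Bigl\{\frac1{2BL}\leq|\theta|\leq\frac2{BL},\quad|\xi_l|\leq\frac2L\textrm{ for all }l\Bigr\},\\
 \Omega&=\Bigl\{|\theta|\leq\frac{R^{-1-\epsilon}}{BL},\quad|\xi_l|\leq\frac{R^{-\epsilon}}{L}\textrm{ for all }l\Bigr\}.
\end{align*}
The Fourier transform of $\nu$ vanishes outside $F$. We have $M=R^m$, $\|\nu\|_1\lesssim1$ and $|F|/|\Omega|\lesssim R^{1+(m+1)\epsilon}$.

Consider an element $\prod_lx_l^{s_l}$ with $s_l\in16B\bbZ$ and $|s_l|\leq16BR$ for all $l$. It maps $F$ and $\Omega$ into a cube $[-\rho,\rho]^{m+1}$ with $\rho\lesssim R/L$, which gives (ii) of Lemma \ref{lem:core}. In particular $\rho<\frac12$, so reduction modulo $1$ plays no role. If $s_l\neq0$, then $|n_ls_l\theta|\geq8/L$ on $F$, so the image of $F$ is disjoint from $F$. This gives (i).

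On the image of $\Omega$ we have $|\theta|\leq R^{-1-\epsilon}/(BL)$ and $|\xi_l|\lesssim R^{-\epsilon}/L$. By \eqref{eq:kappa}, the first moment of $|\nu|$ is $\lesssim BL$ in the direction of $z$, and $\lesssim L$ in the direction of each $y_l$. Hence (iii) holds with $\epsilon_0\lesssim R^{-\epsilon}$.

Since $M^3\rho\lesssim R^{-2}$, Lemma \ref{lem:core} yields
\begin{equation} \label{eq:exponents}
 \|\sigma_1*\nu*\sigma_2\|_{\Lambda,p}\lesssim R^{-\epsilon}+\Bigl(R^{\frac mp-\frac m2}+R^{-2}\Bigr)R^{\frac{1+(m+1)\epsilon}{p}}.
\end{equation}
The assumption $p>2+\frac2m$ means that $\frac{m+1}p<\frac m2$. For small $\epsilon$, all three terms are therefore negative powers of $R$.
\end{proof}

The next lemma is needed only for $\Phi=C_2$. In it, $m=1$ and $p>4$.

\begin{lem} \label{lem:threestep}
Let $\Lambda=V\rtimes\langle x\rangle$, where $V$ has basis $y,z,w$ and
\[
 x^syx^{-s}=yz^{n_1s}w^{n_2s^2},\qquad x^szx^{-s}=zw^{n_3s},\qquad xw=wx,
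\]
with $n_1\neq0$. Let $R$ be a sufficiently large integer, and let $L\geq R^6$. Put
\[
 \nu=\kappa_L[y]*\partial_L[z]*\kappa_{R^2L}[w],
\]
and let $\sigma$ be the uniform probability measure on $\{x^{16j}\mid0\leq j<R\}$. Then $\|\sigma*\nu\|_{\Lambda,p}+\|\nu*\sigma\|_{\Lambda,p}\lesssim R^{-c}$ for some $c>0$.
\end{lem}
\begin{proof}
In the coordinates dual to $y,z,w$, the element $x^s$ acts by
\[
 (\xi,\theta,\omega)\mapsto(\xi-n_1s\theta+n_2s^2\omega,\ \theta-n_3s\omega,\ \omega).
\]
We apply Lemma \ref{lem:core} with one of the sets $S_i$ trivial, $M=R$, and
\begin{align*}
 F&=\Bigl\{|\xi|\leq\frac2L,\quad\frac1{2L}\leq|\theta|\leq\frac2L,\quad|\omega|\leq\frac2{R^2L}\Bigr\},\\
 \Omega&=\Bigl\{|\xi|\leq\frac{R^{-\epsilon}}L,\quad|\theta|\leq\frac{R^{-1-\epsilon}}L,\quad|\omega|\leq\frac{R^{-2-\epsilon}}L\Bigr\}.
\end{align*}
Let $s\in16\bbZ$ with $|s|\leq16R$. Condition (ii) holds with $\rho\lesssim R/L$. If $s\neq0$ and $R\geq256|n_2|$, then on $F$ we have
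\[
 |n_1s\theta-n_2s^2\omega|\geq|s|\Bigl(\frac1{2L}-\frac{32|n_2|}{RL}\Bigr)\geq\frac6L.
\]
Thus $x^sF$ is disjoint from $F$, which gives (i). The set $x^s\Omega$ lies in a bounded dilate of $\Omega$, and the first moments of $|\nu|$ in the three directions are $\lesssim L$, $L$ and $R^2L$. So (iii) holds with $\epsilon_0\lesssim R^{-\epsilon}$. Finally, $|F|/|\Omega|\lesssim R^{1+3\epsilon}$. We obtain the bound
\[
 R^{-\epsilon}+\Bigl(R^{\frac1p-\frac12}+R^{-2}\Bigr)R^{\frac{1+3\epsilon}{p}},
\]
up to a constant. This suffices for small $\epsilon$, because $p>4$.
\end{proof}

We now define the measures. Fix a positive system $\Phi^+$, put $\Phi^-=-\Phi^+$, and write $|\gamma|$ for the absolute value of the height of a root $\gamma$. Let $k\geq1$ and $T=2^k$. A \emph{positive $k$-box} is the uniform probability measure on a set of the form
\[
 \Bigl\{\prod_{\gamma\in\Phi^+}u_\gamma^{t_\gamma}\Bigm|0\leq t_\gamma<\ell_\gamma\Bigr\},\qquad\textrm{where}\quad\ell_\gamma\in\bigl\{T^{3|\gamma|-1},(2T)^{3|\gamma|-1}\bigr\}.
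\]
The product is ordered as in (U1), and we call the $\ell_\gamma$ the sides of the box. A \emph{negative $k$-box} is defined in the same way, using $\Phi^-$.

\begin{lem} \label{lem:boxes}
Let $P$ be a positive $k$-box, and let $\gamma\in\Phi^+$.
\begin{enumerate}
 \item[(a)] For all $j\in\bbZ$, we have $\|P*\delta_{u_\gamma^j}-P\|_1\lesssim T^{-1}(1+|j|/T)$.
 \item[(b)] Suppose that $\ell_\gamma=T^{3|\gamma|-1}$, and let $P'$ be obtained from $P$ by replacing this side by $(2T)^{3|\gamma|-1}$. Let $D$ be the uniform probability measure on $\{u_\gamma^{i\ell_\gamma}\mid0\leq i<2^{3|\gamma|-1}\}$. Then $\|P'-P*D\|_1\lesssim T^{-1}$.
\end{enumerate}
The same holds for negative boxes and $\gamma\in\Phi^-$, with the convolutions taken on the left.
\end{lem}
\begin{proof}
Let $\mathcal B$ be the support of $P$, and let $|j|\leq(2T)^{3|\gamma|-1}$. Let $\mathcal B_j$ be the set obtained from $\mathcal B$ by adding $j$ to the $\gamma$-coordinate. A monomial in coordinates whose roots $\alpha_1,\ldots,\alpha_r$ add up to $\alpha$, with $r\geq2$, has size
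\[
 \lesssim\prod_iT^{3|\alpha_i|-1}=T^{3|\alpha|-r}\leq T^{-1}\ell_\alpha.
\]
By (U2), the sets $\mathcal Bu_\gamma^j$ and $\mathcal B_j$ therefore lie in one coordinate box with sides $\ell_\alpha(1+O(T^{-1}))$. Both have cardinality $|\mathcal B|$, so their symmetric difference has cardinality $\lesssim|\mathcal B|/T$.

Part (b) follows, because the support of $P'$ is the disjoint union of the sets $\mathcal B_{i\ell_\gamma}$. If $|j|\leq T$, then the symmetric difference of $\mathcal B_j$ and $\mathcal B$ has cardinality at most $2|\mathcal B|/T$, since $\ell_\gamma\geq T^2$. This proves (a) for $|j|\leq T$, and the general case follows from the triangle inequality. The argument for negative boxes and left translations is identical.
\end{proof}

The next lemma says that a very long average over an abelian subgroup can be inserted between a positive and a negative box at small cost. Let $h_0$ be the height of the highest root.

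\begin{lem} \label{lem:insertion}
Let $V$ be one of the groups $V_j$ or $V_\beta$ of Examples \ref{exm:sl} and \ref{exm:sp}. There is a $c>0$ such that, for all sufficiently large $k$, there exists $K\in\ell^1(V)$ with $\|K\|_1\lesssim1$ and the following properties.
\begin{enumerate}
 \item[(a)] $\|\delta_{u^i}*K-K\|_1\lesssim T^{-1}$ for every basis element $u$ of $V$ and all $|i|\leq T^{3h_0}$.
 \item[(b)] $N(P*K*Q-P*Q)\lesssim T^{-c}$ for every positive $k$-box $P$, every negative $k$-box $Q$ and every $p$-admissible seminorm $N$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $R=\lfloor T^{1/(3m+5)}\rfloor$ and $L_0=R^{3m+3}$. Then $R^2L_0\leq T$, and $16R^3\leq T$ for large $k$. For $L\geq L_0$, define
\[
 K_L=\begin{cases}
 \textrm{the convolution of the }\kappa_L[u_{ij}],\ i\neq j,&\textrm{if }V=V_j,\\
 \kappa_L[y]*\kappa_L[z]*\kappa_{R^2L}[w]&\textrm{if }V=V_\beta.
 \end{cases}
\]
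Let $J\lesssim k$ be the least integer with $2^JL_0\geq T^{3h_0+1}$, and put $K=K_{2^JL_0}$. Then $\|K\|_1\lesssim1$ and (a) follow from \eqref{eq:kappa}.

The factors of $K_{L_0}$ commute, and their scales are at most $T$. By \eqref{eq:kappa} and Lemma \ref{lem:boxes}(a), the factors belonging to positive roots can be absorbed into $P$, and the others into $Q$. This gives
\[
 \|P*K_{L_0}*Q-P*Q\|_1\lesssim T^{-1}.
\]
It is therefore enough to prove that, for some $c>0$ and all $L\geq L_0$,
\begin{equation} \label{eq:onestep}
 N\bigl(P*(K_{2L}-K_L)*Q\bigr)\lesssim R^{-c}+T^{-1}.
\end{equation}
Indeed, summing \eqref{eq:onestep} over $L=L_0,2L_0,\ldots,2^{J-1}L_0$ gives (b), with a smaller $c$.

To prove \eqref{eq:onestep}, we use the following observation. Let $\sigma_1$ and $\sigma_2$ be convolutions of boundedly many probability measures, each supported on a set $\{u_\gamma^i\mid0\leq i\leq T\}$, with $\gamma\in\Phi^+$ in the case of $\sigma_1$ and $\gamma\in\Phi^-$ in the case of $\sigma_2$. Lemma \ref{lem:boxes}(a) gives $\|P*\sigma_1-P\|_1\lesssim T^{-1}$ and $\|\sigma_2*Q-Q\|_1\lesssim T^{-1}$. By \eqref{eq:bimodule}, every $\nu$ with $\|\nu\|_1\lesssim1$ satisfies
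\begin{equation} \label{eq:absorb}
 N(P*\nu*Q)\lesssim N(\sigma_1*\nu*\sigma_2)+T^{-1}.
\end{equation}
The measures $\sigma_i$ and $\sigma$ of Lemmas \ref{lem:heisenberg} and \ref{lem:threestep} involve exponents of size at most $16R^3\leq T$, so they can be used here.

Suppose first that $V=V_j$. Changing one scale at a time, we write $K_{2L}-K_L$ as a sum of $n-1$ terms. The term indexed by $i\neq j$ is the convolution of $\partial_L[u_{ij}]$ with factors $\kappa_{L_l}[u_{lj}]$, where $l\neq i,j$ and $L_l\in\{L,2L\}$. By Example \ref{exm:sl}, Lemma \ref{lem:heisenberg} applies to this term with
\[
 z=u_{ij},\qquad y_l=u_{lj},\qquad x_l=u_{il},\qquad B=1.
\]
There are $m=n-2$ indices $l$. We put $l$ in $I_1$ if $e_i-e_l\in\Phi^+$, and in $I_2$ otherwise. Now \eqref{eq:onestep} follows from \eqref{eq:absorb} and condition (3) of Definition \ref{dfn:admissible}.

Suppose next that $V=V_\beta$. Then $K_{2L}-K_L=\nu_1+\nu_2+\nu_3$, where
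\begin{align*}
 \nu_1&=\kappa_L[y]*\partial_L[z]*\kappa_{R^2L}[w],\\
 \nu_2&=\kappa_L[y]*\kappa_{2L}[z]*\partial_{R^2L}[w],\\
 \nu_3&=\partial_L[y]*\kappa_{2L}[z]*\kappa_{2R^2L}[w].
\end{align*}
For $\nu_1$ and $\nu_2$ we use an average $\sigma$ over powers of $x$, and for $\nu_3$ an average over powers of $x'$. In \eqref{eq:absorb}, it is placed on the left if the corresponding root is positive, and on the right if it is negative.

The term $\nu_1$ is handled by Lemma \ref{lem:threestep}. In $\nu_2$, we move the factor $\kappa_L[y]$ to the side opposite to $\sigma$, which is possible because $V$ is abelian, and discard it by \eqref{eq:bimodule}. What remains is covered by Lemma \ref{lem:heisenberg}, with $(w,z,x)$ in the role of $(z,y_1,x_1)$ and $B=R^2$. In $\nu_3$, we discard $\kappa_{2R^2L}[w]$ in the same way and apply Lemma \ref{lem:heisenberg} with $(y,z,x')$ in the role of $(z,y_1,x_1)$ and $B=1$. This proves \eqref{eq:onestep}.
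\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:cauchy}]
Let $P_k$ and $Q_k$ be the positive and the negative box with sides $\ell_\gamma=2^{k(3|\gamma|-1)}$, and put $\mu_k=P_k*Q_k$. Then $\sup_g\mu_k(g)\leq\sup_gP_k(g)\to0$.

Since $N(\mu_{k+1}-\mu_k)\leq2$, we may assume that $k$ is large. We pass from $(P_k,Q_k)$ to $(P_{k+1},Q_{k+1})$ by enlarging the $|\Phi|$ sides one at a time. All measures that occur on the way are $k$-boxes.

Consider a step in which $(P,Q)$ is replaced by $(P',Q)$, by enlarging the side of a root $\gamma\in\Phi^+$. Let $D$ be as in Lemma \ref{lem:boxes}(b). Choose $V$ with $u_\gamma$ among its basis elements, and let $K$ be as in Lemma \ref{lem:insertion}. Then
\begin{align*}
 P'*Q-P*Q={}&(P'*Q-P'*K*Q)+(P'-P*D)*K*Q\\
 &+P*(D*K-K)*Q+(P*K*Q-P*Q).
\end{align*}
By Lemma \ref{lem:insertion}(b), applied to $P'$ and to $P$, the first and the last term have seminorm $\lesssim T^{-c}$. The second term has $\ell^1$-norm $\lesssim T^{-1}$ by Lemma \ref{lem:boxes}(b). So does the third, by Lemma \ref{lem:insertion}(a), because the exponents occurring in $D$ are at most $(2T)^{3h_0-1}\leq T^{3h_0}$.

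A step with $\gamma\in\Phi^-$ is treated in the same way, using $\|Q'-D*Q\|_1\lesssim T^{-1}$ and $K*D=D*K$. Adding up the $|\Phi|$ steps gives $N(\mu_{k+1}-\mu_k)\lesssim2^{-ck}+2^{-k}$.
\end{proof}

\section{Simple Lie groups of higher rank contain lattices without Grothendieck's approximation property} \label{sec:lie}
Let $G$ be a connected simple Lie group with Lie algebra $\fg$. Let $\fg_\bbQ$ be a $\bbQ$-form of $\fg$, and let $\fg_\bbZ$ be the $\bbZ$-span of a basis of $\fg_\bbQ$. By the theorem of Borel and Harish-Chandra \cite{bhc}, and because the center of $G$ is discrete,
\[
 G_\bbZ=\{g\in G\mid\Ad(g)\fg_\bbZ=\fg_\bbZ\}
\]
is a lattice in $G$. By an \emph{arithmetic lattice of $\bbQ$-rank $r$} we mean a subgroup of $G$ that is commensurable with such a group $G_\bbZ$, where $\fg_\bbQ$ has $\bbQ$-rank $r$.

\begin{thm} \label{thm:arithmetic}
Let $\Gamma$ be an arithmetic lattice of $\bbQ$-rank $r\geq2$ in $G$. Then $\Gamma$ contains a $\Phi$-family with $m(\Phi)=\max\{1,r-2\}$. Hence the conclusions of Theorem \ref{thm:family} hold for $\Gamma$, with this value of $m$.
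\end{thm}
\begin{proof}
By \cite[Th\'eor\`eme 7.2]{boreltits}, $\fg_\bbQ$ contains a split semisimple subalgebra whose root system consists of the non-multipliable relative roots of $\fg_\bbQ$. This system is reduced and irreducible of rank $r$. If $r=2$, it contains a closed subsystem $\Phi$ of type $A_2$ or $C_2$. If $r\geq3$, it contains a closed subsystem $\Phi$ of type $A_{r-1}$. To see this, use the long roots in types $G_2$ and $F_4$, and for $r\geq3$ delete a vertex of the Dynkin diagram in the remaining types. We obtain an embedding $\iota$ of $\mathfrak{sl}(n,\bbQ)$ or $\mathfrak{sp}(2,\bbQ)$, according to the type of $\Phi$, into $\fg_\bbQ$.

Write $x_\gamma(t)=\exp(tE_\gamma)$, and let $\Pi$ be a positive system. The real unipotent group generated by the $x_\gamma(t)$ with $\gamma\in\Pi$ is simply connected. So $\iota$ integrates to a homomorphism $\exp Z\mapsto\exp\iota(Z)$ from this group to $G$. It is injective, because $\ad\iota(Z)$ is nilpotent and non-zero for $Z\neq0$.

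Each $\ad\iota(E_\gamma)$ is a nilpotent rational matrix. Hence there is a $q\geq1$ such that all the elements $u_\gamma=\exp(q\,\iota(E_\gamma))$ belong to $G_\bbZ$. After $q$ is replaced by a multiple, they belong to $\Gamma$, and they form a $\Phi$-family.
\end{proof}

Theorem B follows from Theorem \ref{thm:arithmetic} and the next lemma. The lemma is known; we include a proof for completeness.

\begin{lem} \label{lem:qform}
The Lie algebra $\fg$ has a $\bbQ$-form whose $\bbQ$-rank equals the real rank of $\fg$.
\end{lem}
\begin{proof}
Let $\fg=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition with involution $\vartheta$. Choose a $\vartheta$-stable Cartan subalgebra containing a maximal abelian subspace $\mathfrak a$ of $\mathfrak p$, and let $\mathcal Q$ be the root lattice of $\fg_\bbC$. Let $\varsigma$ be the conjugation of $\fg_\bbC$ with respect to $\mathfrak k\oplus i\mathfrak p$. It commutes with $\vartheta$, and $\varsigma\vartheta$ is the conjugation with respect to $\fg$.

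Take a Chevalley basis $H_\alpha,X_\alpha$ with $\varsigma X_\alpha=-X_{-\alpha}$, and write $\vartheta X_\alpha=c_\alpha X_{\vartheta\alpha}$. Then
\[
 c_{-\alpha}=\overline{c_\alpha}=c_\alpha^{-1},\qquad c_\alpha c_{\vartheta\alpha}=1,\qquad c_{\alpha+\beta}=\pm c_\alpha c_\beta,
\]
the last relation holding whenever $\alpha+\beta$ is a root. Thus $\alpha\mapsto c_\alpha^2$ extends to a unitary character $\chi$ of $\mathcal Q$ with $\chi\circ\vartheta=\chi^{-1}$. In particular, $\chi^2$ is trivial on the kernel of $1-\vartheta$. Since the circle group is divisible and $\mathcal Q$ is free, there is a unitary character $\chi_1$ of $\mathcal Q$ with $\chi(\alpha)^2\chi_1(\alpha-\vartheta\alpha)^4=1$ for all $\alpha$. Replacing $X_\alpha$ by $\chi_1(\alpha)X_\alpha$, we arrange that $c_\alpha^4=1$.

The $\bbQ(i)$-span of the new basis is stable under $\varsigma\vartheta$, so its intersection with $\fg$ is a $\bbQ$-form. This form contains the elements $H_\alpha-\vartheta H_\alpha$. They span $\mathfrak a$, and they act diagonalizably with integer eigenvalues.
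\end{proof}

\begin{rmk}
The proof of Theorem \ref{thm:arithmetic} needs unipotent subgroups inside the lattice itself. We do not know whether $C^*_\lambda(\Gamma)$ fails the GAP for cocompact lattices or for lattices of $\bbQ$-rank one in simple Lie groups of higher rank.
\end{rmk}

\section{Schur multipliers and arbitrary lattices} \label{sec:schur}
In this section, $1<p<\infty$. For a function $\varphi$ on a second countable locally compact group $G$, let $\|\varphi\|_{p,\mathrm{Schur}}$ be the completely bounded norm of the Schur multiplier with symbol $(g,h)\mapsto\varphi(g^{-1}h)$ on the Schatten class $S^p(L^2(G))$. Following \cite[Definition 2.2]{ldls}, the group $G$ has the $\apschur$ if there is a net in $A(G)$ that is bounded in this norm and converges to $1$ uniformly on compact sets. We use three published results.
\begin{enumerate}
 \item[(S1)] The $\apschur$ is unchanged when $p$ is replaced by $p'$. A lattice in $G$ has it if and only if $G$ does \cite[Proposition 2.3 and Theorem 2.5]{ldls}.
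 \item[(S2)] If $\Gamma$ is countable and discrete and $L^p(L(\Gamma))$ has the OAP, then $\Gamma$ has the $\apschur$ \cite[Corollary 3.13]{ldls}.
 \item[(S3)] If $\Lambda$ is discrete and amenable, then the Fourier multiplier $M_\varphi:\lambda_g\mapsto\varphi(g)\lambda_g$ has norm at most $\|\varphi\|_{p,\mathrm{Schur}}$ on $L^p(L(\Lambda))$ \cite{neuwirthricard}.
\end{enumerate}

\begin{thm} \label{thm:schur}
Let $\Gamma$ be a countable group containing a $\Phi$-family, and suppose that $p$ satisfies \eqref{eq:range} with $m=m(\Phi)$. Then $\Gamma$ does not have the $\apschur$.
\end{thm}
\begin{proof}
By (S1), we may assume that $p>2+\frac2m$. For $a\in\ell^1(\Gamma)$, write $\langle a,\varphi\rangle=\sum_ga(g)\varphi(g)$, and put
\[
 N(a)=\sup\bigl\{|\langle a,\varphi\rangle|\bigm|\|\varphi\|_{p,\mathrm{Schur}}\leq1\bigr\}.
\]
We check that $N$ is $p$-admissible. Condition (1) holds because $\|\varphi\|_\infty\leq\|\varphi\|_{p,\mathrm{Schur}}$. Condition (2) holds because translating $\varphi$ only permutes the rows and columns of its symbol. For (3), let $\|\varphi\|_{p,\mathrm{Schur}}\leq1$, and let $\Lambda$ be an amenable subgroup. Restriction to $\Lambda$ does not increase the norm of $\varphi$. By (S3), the functional $x\otimes y\mapsto\tau(M_\varphi(x)y)$ is then contractive on $L^p(L(\Lambda))\ptp L^{p'}(L(\Lambda))$, and it maps $\Delta(a)$ to $\langle a,\varphi\rangle$.

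If $\varphi\in A(\Gamma)$, then $\varphi$ vanishes at infinity, so $\langle\mu_l,\varphi\rangle\to0$. Proposition \ref{prp:cauchy} now gives
\[
 |\langle\mu_k,\varphi\rangle|\leq\frac{C_1e^{-C_2k}}{1-e^{-C_2}}\,\|\varphi\|_{p,\mathrm{Schur}},\qquad k\geq1.
\]
Along a bounded net converging pointwise to $1$, the left-hand side would tend to $1$ for every $k$. This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Theorem \ref{thm:arithmetic} and Lemma \ref{lem:qform}, some lattice in $G$ contains a $\Phi$-family with $m(\Phi)=\max\{1,r-2\}$. For $G=\SL(n,\bbR)$, we use the lattice $\SL(n,\bbZ)$ instead, for which $m(\Phi)=n-2$. This lattice fails the $\apschur$ by Theorem \ref{thm:schur}. By (S1), so do $G$ and all its lattices. The result follows from (S2).
\end{proof}

\begin{rmk}
Lai and Liu proved that $\SL(3,\bbZ)$ has the $\apschur$ for $\frac43\leq p\leq4$ \cite{lailiu}. By the proof of Theorem \ref{thm:schur}, the range $p>4$ in Proposition \ref{prp:cauchy} is therefore optimal for $\Phi=A_2$. We make no claim about the GAP for exponents outside the range \eqref{eq:range}.
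\end{rmk}

\begin{thebibliography}{99}

\bibitem{bhc} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem{boreltits} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem{burger} M. Burger, \emph{Kazhdan constants for $\SL(3,\bbZ)$}, J. Reine Angew. Math. 413 (1991).

\bibitem{enflo} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. 130 (1973).

\bibitem{ghw} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).

\bibitem{hkdl} U. Haagerup, S. Knudby and T. de Laat, \emph{A complete characterization of connected Lie groups with the Approximation Property}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{haagerupkraus} U. Haagerup and J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994).

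\bibitem{hdl} U. Haagerup and T. de Laat, \emph{Simple Lie groups without the Approximation Property}, Duke Math. J. 162 (2013).

\bibitem{hdl2} U. Haagerup and T. de Laat, \emph{Simple Lie groups without the Approximation Property II}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{huangxu} J. Huang and R. Xu, \emph{The uniform approximation property for Schatten classes}, arXiv:2611.40930. We refer to the version with this title; the preprint is also listed as \emph{Approximation properties and local matrix structure in noncommutative $L_p$-spaces}.

\bibitem{jnrx} M. Junge, N. J. Nielsen, Z.-J. Ruan and Q. Xu, \emph{$\mathcal{COL}_p$ spaces: the local structure of non-commutative $L_p$ spaces}, Adv. Math. 187 (2004).

\bibitem{delaat} T. de Laat, \emph{Approximation properties for noncommutative $L^p$-spaces associated with lattices in Lie groups}, J. Funct. Anal. 264 (2013).

\bibitem{dldls} T. de Laat and M. de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. 737 (2018).

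\bibitem{dldls2} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

\bibitem{lafforgue} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{ldls} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).

\bibitem{lailiu} X. Lai and S. Liu, \emph{Sharp exponents for completely bounded Schur approximation on $\SL_3$ groups}, arXiv:2612.13184. We refer to the version with this title; the preprint is also listed as \emph{Completely contractive approximation on noncommutative $L^p$-spaces of $\SL_3$ lattices}.

\bibitem{liao} B. Liao, \emph{Approximation properties for $p$-adic symplectic groups and lattices}, arXiv:1509.04814.

\bibitem{lt} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

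\bibitem{neuwirthricard} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. 63 (2011).

\bibitem{oppenheim} I. Oppenheim, \emph{Banach property (T) for $\SL_n(\bbZ)$ and its applications}, Invent. Math. 234 (2023).

\bibitem{dlskakeya} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{shalom} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES 90 (1999).

\bibitem{steinberg} R. Steinberg, \emph{Lectures on Chevalley Groups}, University Lecture Series 66, Amer. Math. Soc., 2016.

\bibitem{szankowski} A. Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. 147 (1981).

\end{thebibliography}

\end{document}
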